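\documentclass[12pt,a4paper]{amsart}

\usepackage{fullpage}
\usepackage{amssymb}
\usepackage{enumerate}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\CO}{{\mathcal O}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fd}{{\mathfrak d}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\Gal}{\operatorname{Gal}}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}

\numberwithin{equation}{section}

\begin{document}

\title[Four iterates decide stability]%
      {Four iterates decide the stability \\ of an integral quadratic polynomial}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We prove that all iterates of a quadratic polynomial $f \in \Z[x]$ are
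  irreducible over~$\Q$ as soon as the fourth iterate is. More generally, for
  every~$D$ there is an effectively computable~$N(D)$ such that a quadratic
  polynomial with integral coefficients in a number field of degree~$D$ has all
  its iterates irreducible as soon as the $N(D)$th iterate is.

  For an arbitrary quadratic polynomial~$f$ over a number field~$K$, we obtain
  a number~$N$, independent of $b \in K$, such that the irreducibility of
  $f^{\circ N} - b$ implies that of $f^{\circ n} - b$ for all~$n$.
  All results are unconditional.
\end{abstract}

\maketitle

%=============================================================================

\section{Introduction}

We show that a bounded number of iterates determines whether a quadratic polynomial
\begin{equation} \label{E:f}
  f(x) = k_2 x^2 + k_1 x + k_0
\end{equation}
with integral coefficients is stable. Here $f \in K[x]$ is called \emph{stable}
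over the field~$K$ if its iterates $f^{\circ n}$, $n \ge 1$, are all irreducible
over~$K$. We set
\[ c(f) = k_0 k_2 + \frac{k_1}{2} - \frac{k_1^2}{4} \,. \]

\begin{Theorem} \label{T:Z}
  Let $f \in \Z[x]$ be quadratic, not necessarily monic. If $f^{\circ 4}$ is
  irreducible over~$\Q$, then $f$ is stable over~$\Q$. If $c(f) \notin 4\Z$,
  then it is enough that $f^{\circ 3}$ be irreducible.
\end{Theorem}

The second statement is best possible: for $f = x^2 - x - 1$, the second iterate
is irreducible, but
\[ f^{\circ 3}(x) = (x^4 - 3x^3 + 4x - 1)(x^4 - x^3 - 3x^2 + x + 1) \,. \]
There are infinitely many monic examples of this kind; see \cite{Goksel} and~\cite{IJOSS}.
Over number fields, we obtain a bound that depends only on the degree of the field.

\begin{Theorem} \label{T:OK}
  For every $D \ge 1$ there is an effectively computable integer~$N(D)$ with the
  following property. If $K$ is a number field of degree~$D$ and $f \in \CO_K[x]$
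  is a quadratic polynomial such that $f^{\circ N(D)}$ is irreducible over~$K$,
  then $f$ is stable over~$K$.
\end{Theorem}

One says that $f^{\circ n}$ is \emph{newly reducible} if it is reducible and
$f^{\circ(n-1)}$ is not. Fein and Schacher~\cite{FS} showed that for every~$n$ this
happens over a suitable number field; by~\cite{Stoll1992}, one can even take
$f = x^2 + 1$ (see the introduction of~\cite{CCFHJO}). So $N(D)$ has to grow with~$D$.
Illig, Jones, Orvis, Segawa and Spinale \cite[Question~1.10]{IJOSS} ask whether
the smallest possible degree of such a number field tends to infinity with~$n$.
Theorem~\ref{T:OK} says that it does for quadratic polynomials with integral coefficients.

The earlier results that we know of restrict either the family of polynomials or
the iterate. Jones \cite[Section~4]{Jones2008} shows that, for a given critical point,
all but finitely many monic quadratics in~$\Z[x]$ with irreducible second iterate are
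stable. Goksel~\cite{Goksel} treats the three families with $c(f) \in \{0,-1,-2\}$,
and \cite{DHJMS} gives sufficient conditions for the stability of $x^2 + 1/m$, $m \in \Z$.
In~\cite{CCFHJO}, Faltings' theorem is used to get finiteness results when the critical
point and~$n$ are both fixed. Stoll~\cite{Stoll2019} proves for $f_c(x) = x^2 + c$ with
$c \in \Q$ that the irreducibility of~$f_c^{\circ 2}$ implies that of~$f_c^{\circ 6}$,
and under GRH that of~$f_c^{\circ 10}$. He does this by determining the rational points
on the curves $y^2 = A_n(x)$, where
\[ A_n(c) = f_c^{\circ n}(0) \,, \]
for one~$n$ at a time.

To state our general result, we pass to a normal form. If $f$ is as in~\eqref{E:f},
$c = c(f)$ and $\ell(x) = k_2 x + k_1/2$, then $\ell \circ f = f_c \circ \ell$, and so
\begin{equation} \label{E:normal}
  k_2 \bigl(f^{\circ n}(x) - z\bigr) = f_c^{\circ n}(\ell(x)) - \ell(z) \,.
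\end{equation}
It is therefore enough to study the polynomials $f_c^{\circ n} - b$.
For $c$ in a number field~$K$, we define
\[ \nu(c) = \min_{\iota \colon K \to \bar{\Q}_2} \max\{0, -v_2(\iota(c))\} \,, \]
where $v_2(2) = 1$. For $c \in \Q$, this is the exponent of~$2$ in the denominator of~$c$.

\begin{Theorem} \label{T:main}
  Let $K$ be a number field of degree~$D$ and let $b, c \in K$. Assume that
  $f_c^{\circ n} - b$ is reducible over~$K$, and that $n$ is minimal with this property.
  \begin{enumerate}[\upshape(1)]\addtolength{\itemsep}{6pt}
    \item \label{T:main1} If $\nu(c) = 0$, then $n \le 4 + \log_2 D$.
    \item \label{T:main2} If $K = \Q$, then $n \le \max\{4, \nu(c) + 2\}$.
    \item \label{T:main3} In all cases, $n \le C(D) (1 + \nu(c))$, where $C(D)$ is
          effectively computable and depends only on~$D$.
  \end{enumerate}
\end{Theorem}

None of these bounds involves~$b$. This gives a version of Hilbert's irreducibility
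theorem for all iterates at once.

\begin{Corollary} \label{C:thin}
  Let $f$ be any quadratic polynomial over a number field~$K$. The set of $z \in K$
  such that $f^{\circ n} - z$ is reducible over~$K$ for some~$n$ is thin.
\end{Corollary}

\begin{proof}
  By \eqref{E:normal} and Theorem~\ref{T:main}, there is a single~$N$ such that this is
  the set of~$z$ for which $f^{\circ N} - z$ is reducible. The polynomial
  $f^{\circ N}(x) - T$ is irreducible over~$K(T)$, so its reducible specializations
  form a thin set.
\end{proof}

The idea of the proof is as follows. If $n \ge 2$ is as in Theorem~\ref{T:main}, then
\[ f_c^{\circ n}(x) - b = g(x) g(-x) \]
for some $g \in K[x]$. Setting $x = 0$ gives the usual condition that $A_n(c) - b$ is
a square. We keep the whole factorization and study it over the completions of~$K$.
At a prime above~$2$ where $c$ is integral, it forces the ramification index to be at
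least~$2^{n-4}$. At an odd prime~$\fp$ dividing~$A_r(c)$ for some small~$r$, it forces
the norm of~$\fp$ to be $2$-adically close to~$\pm 1$. We do not know these primes
individually, but we do know their product, and so we obtain $2$-adic approximate
equations for the conjugates of~$1/c$. The finiteness of the set of solutions of unit
equations, together with the Nullstellensatz, limits the precision to which these
equations can hold.

We are not able to remove the dependence on~$\nu(c)$. In particular, we do not settle
whether the irreducibility of~$f_c^{\circ 2}$ implies stability for \emph{every}
$c \in \Q$. We also leave open whether the third iterate is sufficient in
Theorem~\ref{T:Z} when $c(f) \in 4\Z$.

The local results are in Section~\ref{S:local}. We apply them over~$\Q$ in
Section~\ref{S:Q} and over general number fields in Section~\ref{S:K}.
Section~\ref{S:example} contains an example showing that our bound over~$\Q_2$ is attained.

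%=============================================================================

\section{Local obstructions to newly reducible iterates} \label{S:local}

All fields have characteristic zero or are finite of odd order. The derivative
of~$f_c^{\circ n}$ is $2^n \prod_{j=0}^{n-1} f_c^{\circ j}$, so
\begin{equation} \label{E:sep}
  \text{$f_c^{\circ n} - b$ is separable} \iff b \notin \{A_1(c), \ldots, A_n(c)\} \,.
\end{equation}

\begin{Definition}
  Let $F$ be a field, $b, c \in F$ and $n \ge 2$. We say that $(c,b)$ is
  \emph{$n$-split} over~$F$ if $f_c^{\circ n}(x) - b$ is separable and equal to
  $g(x) g(-x)$ for some monic $g \in F[x]$.
\end{Definition}

This property is preserved under field extensions. If $F$ is a $p$-adic field with
$p$~odd and $b$ and~$c$ are integral, then $g$ has integral coefficients, so the property
passes to the residue field whenever the reduction of $f_c^{\circ n} - b$ is separable.

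Part~\eqref{L:split3} of the next lemma is well known; see \cite[Proposition~2.6]{JB}
and~\cite[Section~2]{IJOSS}.

\begin{Lemma} \label{L:split}
  Let $b, c \in F$ and $n \ge 2$.
  \begin{enumerate}[\upshape(1)]\addtolength{\itemsep}{6pt}
    \item \label{L:split1}
          If $f_c^{\circ n} - b$ is separable, then the following are equivalent.
          \begin{enumerate}[\upshape(a)]
            \item $(c,b)$ is $n$-split over~$F$.
            \item No root~$\beta$ of $f_c^{\circ n} - b$ is conjugate to~$-\beta$ over~$F$.
            \item For each root~$\alpha$ of $f_c^{\circ(n-1)} - b$, the element
                  $\alpha - c$ is a square in~$F(\alpha)$.
          \end{enumerate}
    \item \label{L:split2}
          If $(c,b)$ is $n$-split over~$F$ and $f_c^{\circ j}(b') = b$ with $j \le n-2$,
          then $(c,b')$ is $(n-j)$-split over~$F(b')$.
    \item \label{L:split3}
          If $f_c^{\circ(n-1)} - b$ is irreducible and $f_c^{\circ n} - b$ is reducible
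          over~$F$, then $(c,b)$ is $n$-split over~$F$.
  \end{enumerate}
\end{Lemma}

\begin{proof} \strut
  \begin{enumerate}[(1)]\addtolength{\itemsep}{6pt}
    \item Negation permutes the Galois orbits of roots of $f_c^{\circ n} - b$. Both (a)
          and~(b) say that it fixes no orbit; we obtain~$g$ by choosing one orbit
          from each pair. An automorphism sending $\beta$ to~$-\beta$ fixes
          $\alpha = f_c(\beta)$, so one exists if and only if $\beta \notin F(\alpha)$.
          Since $\beta^2 = \alpha - c$, (b) is equivalent to~(c).
    \item The polynomial $f_c^{\circ(n-j)} - b'$ divides $f_c^{\circ n} - b$, so it is
          separable and inherits~(b).
    \item If $b = A_j(c)$ with $j \ge 1$, then $f_c - b = x^2 - A_{j-1}(c)^2$ is reducible,
          and then so is $f_c^{\circ(n-1)} - b$. Hence $f_c^{\circ n} - b$ is separable.
          Each of its roots~$\beta$ has degree less than~$2^n$, while $f_c(\beta)$ has
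          degree~$2^{n-1}$. So $F(\beta) = F(f_c(\beta))$, which gives~(c).
    \qedhere
  \end{enumerate}
\end{proof}

We will use part~\eqref{L:split2} frequently to move to a more convenient base point.

Now let $F$ be a finite extension of~$\Q_p$, and let $v$ be the valuation on~$\bar{F}$
with $v(p) = 1$. We record two observations. First, if $\pm b'$ are the roots
of $f_c - b$, then $(b' - c) + (-b' - c) = -2c$. So we can choose a root~$b'$ such that
\begin{equation} \label{E:child}
  v(b' - c) \le v(2c) \,.
\end{equation}
If $(c,b)$ is $n$-split, then $v(b - c)$ and $v(b' - c)$ are finite by~\eqref{E:sep}.

Second, let $m = 2^{n-1}$ and $\lambda \in \bar{F}^\times$, and set
$P(x) = \lambda^{-m} f_c^{\circ(n-1)}(\lambda x)$. Then
\begin{equation} \label{E:scale}
  \lambda^{-2m} \bigl(f_c^{\circ n}(\lambda x) - b\bigr) = P(x)^2 - (b - c) \lambda^{-2m} \,,
\end{equation}
and $P$ is obtained from~$x$ by applying the maps $z \mapsto z^2 + c \lambda^{-2^j}$
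for $j = 1, \ldots, n-1$ in turn. If
\begin{equation} \label{E:far}
  v(c) \ge 0 \qquad\text{and}\qquad v(b - c) < 2 v(c)
\end{equation}
and we take~$\lambda$ with $\lambda^{2m} = b - c$, then all the constants
$c \lambda^{-2^j}$ have positive valuation $v(c) - 2^{j-n} v(b-c)$. In this case
$P$ has integral coefficients and reduces to~$x^m$ modulo the maximal ideal.

We begin with the case $p = 2$.

\begin{Lemma} \label{L:wild}
  Let $F$ be a finite extension of~$\Q_2$ with ramification index~$e$. Assume that
  $(c,b)$ is $n$-split over~$F$ and that $v(c) \ge 0$, and write $w = v(b - c)$.
  \begin{enumerate}[\upshape(1)]\addtolength{\itemsep}{6pt}
    \item \label{L:wild1} If $0 \le w < 2$, then $2^n \le (2 - w) e$.
    \item \label{L:wild2} If $w < 2 v(c)$, then $2^{n-2} \le e$.
  \end{enumerate}
\end{Lemma}

\begin{proof}
  We use~\eqref{E:scale}, with $\lambda = 1$ for~\eqref{L:wild1} and with
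  $\lambda^{2m} = b - c$ for~\eqref{L:wild2}. Put $\varepsilon = (b-c) \lambda^{-2m}$
  and $t = v(\varepsilon)/2$; then $t = w/2$ and $t = 0$, respectively, so $0 \le t < 1$.
  In both cases $P$ is a composition of maps $z \mapsto z^2 + \text{const}$ with
  integral constants. Writing $A = P(0)$, we therefore have $P \equiv x^m + A \bmod 2$, and so
  \[ P^2 \equiv x^{2m} + 2 A x^m + A^2 \bmod 4 \,. \]
  Let $G(x) = \lambda^{-m} g(\lambda x) = \sum_{i=0}^m \gamma_i x^{m-i}$. Then
  $\gamma_0 = 1$, $\lambda^i \gamma_i \in F$ and
  \[ G(x) G(-x) = P(x)^2 - \varepsilon \,; \]
  in particular, the~$\gamma_i$ are integral. The constant terms give
  $(A - \gamma_m)(A + \gamma_m) = \varepsilon$. The two factors are congruent mod~$2$
  and $v(\varepsilon) < 2$, so both have valuation~$t$.

  For $0 < i < m$, the coefficient of~$x^{2m-2i}$ in $G(x) G(-x)$ is
  \[ (-1)^i \gamma_i^2 + 2 \sum_{\substack{0 \le j < k \le m \\ j + k = 2i}} (-1)^j \gamma_j \gamma_k \,. \]
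  It is divisible by~$2$, so $v(\gamma_i) \ge \frac{1}{2}$. It follows that the terms
  $2 \gamma_j \gamma_k$ with $0 < j < k < m$ vanish mod~$4$. What remains are the following
  congruences mod~$4$.
  \begin{equation} \label{E:cong}
    \gamma_i^2 \equiv
      \begin{cases}
        2 \gamma_{2i}, & 0 < i < m/2, \\
        2 (A + \gamma_m), & i = m/2, \\
        2 \gamma_m \gamma_{2i-m}, & m/2 < i < m.
      \end{cases}
  \end{equation}
  Set $\delta_i = 1 - v(\gamma_i)$. Then \eqref{E:cong} shows that
  $\delta_{m/2} = (1-t)/2 > 0$, and that $\delta_i = \delta_{2i}/2$ whenever $0 < i < m/2$
  and $\delta_{2i} > 0$. Hence $\delta_1 = (1-t)/m$.

  In case~\eqref{L:wild1}, $\gamma_1 \in F$, so $\delta_1 \ge 1/e$, which is the claim.

  In case~\eqref{L:wild2}, we can assume that $m \ge 4$. Here $v(A) > 0$, so $\gamma_m$
  is a unit, and the last line of~\eqref{E:cong} gives $\delta_{3m/4} = \frac{1}{4}$.
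  Halving the index repeatedly, we find that $\delta_3 = 1/m = \delta_1$. So the element
  $\gamma_3/\gamma_1^3$ of~$F$ has valuation $2/m - 2$, and $m/2$ divides~$e$.
\end{proof}

\begin{Proposition} \label{P:two}
  Let $F$ be a finite extension of~$\Q_2$ with ramification index~$e$. If $(c,b)$ is
  $n$-split over~$F$ and $v(c) \ge 0$, then $2^{n-4} \le e$. If in addition $v(c) \le 1$,
  then $2^{n-3} \le e$.
\end{Proposition}

\begin{proof}
  We can assume that $n \ge 4$. If $v(b) < 0$, then Lemma~\ref{L:wild}~\eqref{L:wild2}
  applies directly, so let $b$ be integral. Choose $b'$ as in~\eqref{E:child}. Then
  $(c,b')$ is $(n-1)$-split over $F' = F(b')$, which has ramification index at most~$2e$,
  and $w' = v(b' - c)$ satisfies $0 \le w' \le 1 + v(c)$.

  If $v(c) > 1$, then $w' < 2 v(c)$, and Lemma~\ref{L:wild}~\eqref{L:wild2} gives
  $2^{n-3} \le 2e$. If $w' < 2$, then Lemma~\ref{L:wild}~\eqref{L:wild1} gives
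  $2^{n-1} \le 4e$.

  This leaves the case $v(c) = 1$, $w' = 2$. Write $\pm b' = c + 4 \xi_\pm$. The~$\xi_\pm$
  are integral, and their sum is the unit~$-c/2$, so their residues are distinct. As they are
  the roots of a monic quadratic polynomial over~$\CO_F$, the extension $F'/F$ is unramified.
  One of them, say~$\xi$, has residue different from that of~$(c/2)^2$. Then
  $b'' = 2 \sqrt{\xi}$ satisfies $f_c^{\circ 2}(b'') = b$ and $v(b'' - c) = 1$, and
  $F(b'')$ has ramification index at most~$2e$. Lemma~\ref{L:wild}~\eqref{L:wild1},
  applied to~$(c,b'')$, gives $2^{n-2} \le 2e$.
\end{proof}

We now turn to odd~$p$. When $f_c$ reduces to $x^2$ or $x^2 - 2$, Frobenius acts on
the roots by affine maps, and we can use the following fact.

\begin{Lemma} \label{L:affine}
  Let $n \ge 3$, let $q$ be odd and let $\sigma(t) = q t + s$ be an affine map
  on~$\Z/2^n\Z$. Assume that no orbit of~$\sigma$ contains two elements that differ
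  by~$2^{n-1}$. Then $q \equiv \pm 1 \bmod 2^n$.
\end{Lemma}

\begin{proof}
  No power of~$\sigma$ is a nontrivial translation, since a further power would be the
  translation by~$2^{n-1}$. Suppose that some power has the form
  $\tau(t) = (1 + 2^{n-1}) t + s'$. Then $\tau^2$ is the translation by
  $2 (1 + 2^{n-2}) s'$, so $2^{n-1} \mid s'$. But then $\tau(t) - t = 2^{n-1}$ for
  $t = 0$ or $t = 1$, a contradiction.

  So $1 + 2^{n-1}$ is not a power of~$q$ in~$(\Z/2^n\Z)^\times$. This leaves only
  $q \equiv \pm 1$ and $q \equiv -1 + 2^{n-1}$. In the last case, $\sigma^2$ is the
  translation by~$2^{n-1} s$, so $s$ is even. Since $q - 1$ is twice an odd number, we can
  then solve $\sigma(t) - t = 2^{n-1}$, again a contradiction.
\end{proof}

\begin{Lemma} \label{L:power}
  Let $F$ be a finite extension of~$\Q_p$, $p$ odd, with residue field~$\F_q$.
  If $(c,b)$ is $n$-split over~$F$ with $n \ge 3$ and satisfies~\eqref{E:far}, then
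  $q \equiv \pm 1 \bmod 2^n$.
\end{Lemma}

\begin{proof}
  Take $\lambda$ with $\lambda^{2^n} = b - c$. The polynomial in~\eqref{E:scale} reduces
  to $x^{2^n} - 1$. Let $\zeta \in \bar{\F}_q$ have order~$2^n$. We can label the
  roots of $f_c^{\circ n} - b$ as~$\beta_t$, $t \in \Z/2^n\Z$, in such a way that
  $\beta_t/\lambda$ reduces to~$\zeta^t$; then $-\beta_t = \beta_{t + 2^{n-1}}$.
  Let $\sigma \in \Gal(\bar{F}/F)$ lift Frobenius. The root of unity
  $\sigma(\lambda)/\lambda$ reduces to some~$\zeta^s$, and
  $\sigma(\beta_t) = \beta_{qt+s}$. Now apply Lemma~\ref{L:split}~\eqref{L:split1}
  and Lemma~\ref{L:affine}.
\end{proof}

\begin{Lemma} \label{L:cheb}
  If $(-2,b)$ is $n$-split over~$\F_q$, then $q \equiv \pm 1 \bmod 2^n$.
  If in addition $b = 0$, then $q \equiv \pm 1 \bmod 2^{n+2}$.
\end{Lemma}

\begin{proof}
  We have $f_{-2}(z + z^{-1}) = z^2 + z^{-2}$. Choose $\xi \in \bar{\F}_q$ with
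  $\xi^{2^n} + \xi^{-2^n} = b$, and let $\zeta$ have order~$2^n$. The roots of
  $f_{-2}^{\circ n} - b$ are the $\beta_t = \xi \zeta^t + (\xi \zeta^t)^{-1}$,
  $t \in \Z/2^n\Z$; they are distinct by separability, and $-\beta_t = \beta_{t+2^{n-1}}$.
  Since $\xi^q$ satisfies the same equation as~$\xi$, we have
  $\xi^q = (\xi \zeta^s)^{\pm 1}$ for some~$s$, and so $\beta_t^q = \beta_{\pm qt + s}$.
  The first claim follows from Lemma~\ref{L:affine} (it is trivial for $n = 2$).

  If $b = 0$, then $\xi$ has order~$2^{n+2}$. The group $(\Z/2^{n+2}\Z)^\times/\{\pm 1\}$
  is a cyclic $2$-group. If the class of~$q$ is nontrivial, then some power of~$q$ is
  $\equiv \pm(1 + 2^{n+1})$, and the corresponding power of Frobenius sends $\beta_0$
  to~$-\beta_0$. This is impossible.
\end{proof}

\begin{Proposition} \label{P:odd}
  Let $p$ be odd and $n \ge 4$, and assume that $(c,b)$ is $n$-split over~$\Q_p$.
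  \begin{enumerate}[\upshape(1)]\addtolength{\itemsep}{6pt}
    \item \label{P:odd1} If $0 < v(c) < \infty$, then $p^{v(c)} \equiv \pm 1 \bmod 2^{n-1}$.
    \item \label{P:odd2} If $v(c + 2) > 0$, then $p \equiv \pm 1 \bmod 2^{n-1}$.
  \end{enumerate}
\end{Proposition}

\begin{proof} \strut
  \begin{enumerate}[(1)]\addtolength{\itemsep}{6pt}
    \item By Lemma~\ref{L:power}, we can assume that $v(b - c) \ge 2 v(c)$. Choose $b'$
          as in~\eqref{E:child} and let $F' = \Q_p(b')$. Since $v(b') \ge v(c)$, we have
          $v(b' - c) = v(c)$. So Lemma~\ref{L:power} applies to~$(c,b')$ and shows that
          the size of the residue field of~$F'$ is $\equiv \pm 1 \bmod 2^{n-1}$. We are
          done if this size is~$p$. Otherwise, $F'$ is the unramified quadratic extension
          and $p^2 \equiv 1 \bmod 2^{n-1}$. As $(c,b')$ is $(n-1)$-split, the element
          \[ f_c^{\circ(n-1)}(0) - b' = A_{n-2}(c)^2 + (c - b') \]
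          is a square in~$F'$. Its valuation is~$v(c)$, so $v(c)$ is even, and the claim follows.
    \item By Lemma~\ref{L:power}, we can assume that $b \in \Z_p$. Modulo~$p$, we have
          $A_j(c) \equiv \pm 2$ for all $j \ge 1$. So if $b \not\equiv \pm 2 \bmod p$, we can
          reduce mod~$p$ and use Lemma~\ref{L:cheb}.

          If $b \equiv 2$, then $f_c - b$ has a root in~$\Z_p$ that is $\equiv -2$. So
          in both remaining cases there are $k \in \{n-1, n\}$ and $b_1 \equiv -2 \bmod p$
          such that $(c,b_1)$ is $k$-split over~$\Q_p$. The roots of $f_c - b_1$ reduce to~$0$,
          so $(-2,0)$ is $(k-1)$-split over~$\F_{p^2}$. By Lemma~\ref{L:cheb},
          $p^2 \equiv 1 \bmod 2^{k+1}$, hence $p \equiv \pm 1 \bmod 2^k$.
    \qedhere
  \end{enumerate}
\end{proof}

Over a general number field, there may be no odd prime dividing $c$ or~$c+2$.
We therefore need an obstruction at primes where $0$ is periodic of arbitrary period.
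When the critical point is periodic, the field generated by all iterated preimages of~$b$
contains all roots of unity of $2$-power order; see \cite{Pink}, \cite{ABCCF}, \cite{HJ},
\cite{FP} and~\cite{BGJT}. The next proof adapts the repeated extraction of square roots
that lies behind this fact. The new point is that splitting at the single level~$n$
forces splitting at the levels $n-r$, $n-2r$, \dots, so that the roots of unity end up in
an extension of bounded degree.

\begin{Proposition} \label{P:periodic}
  Let $r \ge 2$, and assume that $(c,b)$ is $n$-split over~$\F_q$ and that $A_r(c) = 0$. Then
  \[ v_2(q^2 - 1) \ge \frac{n}{r} - r + 1 \,. \]
\end{Proposition}

\begin{proof}
  We work over $F = \F_{q^2}$, so that $-1$ is a square. For $0 \le j \le n$, let $E_j$ be
  the \'etale algebra $F[x]/\langle f_c^{\circ j}(x) - b \rangle$, and let $\theta_j \in E_j$
  be the image of~$x$. Setting $\theta_{j-1} = f_c(\theta_j)$, we can identify
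  \[ E_j = E_{j-1}[x]/\langle x^2 - (\theta_{j-1} - c) \rangle \,. \]
  Here $\theta_{j-1} - c$ is a unit by~\eqref{E:sep}. For $z \in F$, the norm of
  $\pm(z - \theta_j)$ from $E_j$ to~$E_{j-1}$ is $f_c(z) - \theta_{j-1}$. So for $r < k \le n$,
  \begin{equation} \label{E:norm}
    N_{E_{k-1}/E_{k-r}}(\theta_{k-1} - c) = A_r(c) - \theta_{k-r} = -\theta_{k-r} \,.
  \end{equation}

  Write $n = k_0 + t r$ with $1 \le k_0 \le r$. We claim that for $0 \le j \le t$ and
  $k = n - jr$,
  \[ \text{$\theta_{k-1} - c$ is a $2^{j+1}$th power and $-1$ is a $2^j$th power in~$E_{k-1}$.} \]
  For $j = 0$ this follows from Lemma~\ref{L:split}~\eqref{L:split1}. Assume it for
  some $j < t$. By~\eqref{E:norm}, $-\theta_{k-r}$ is a $2^{j+1}$th power in~$E_{k-r}$.
  Its norm $c - \theta_{k-r-1}$ is then a square in~$E_{k-r-1}$, and so
  $\theta_{k-r-1} - c = y^2$ for some unit $y \in E_{k-r-1}$. This gives two homomorphisms
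  of $E_{k-r-1}$-algebras $E_{k-r} \to E_{k-r-1}$, sending $\theta_{k-r}$ to $y$ and to~$-y$.
  Applying them to~$-\theta_{k-r}$, we see that $y$ and~$-y$ are both $2^{j+1}$th powers
  in~$E_{k-r-1}$. So their quotient~$-1$ is a $2^{j+1}$th power, and $y^2$ is a
  $2^{j+2}$th power. This proves the claim.

  Since $E_{k_0-1}$ is obtained from~$\F_{q^2}$ by adjoining at most $r-1$ successive
  square roots, it maps to the field with $q^{2^r}$~elements. By the claim for $j = t$, this
  field contains an element of order~$2^{t+1}$. Therefore
  \[ \frac{n}{r} \le t + 1 \le v_2(q^{2^r} - 1) = v_2(q^2 - 1) + r - 1 \,. \qedhere \]
\end{proof}

\begin{Corollary} \label{C:periodic}
  Let $F$ be a finite extension of~$\Q_p$, $p$ odd, with residue field~$\F_q$.
  Assume that $(c,b)$ is $n$-split over~$F$ and that $v(A_r(c)) > 0$ for some $r \ge 2$. Then
  \[ v_2(q^2 - 1) \ge \frac{n}{r} - r - 2 \,. \]
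\end{Corollary}

\begin{proof}
  We can assume that $n \ge 4$. Since $A_r \in \Z[x]$ is monic, $c$ is integral.
  If $v(b) < 0$, then Lemma~\ref{L:power} applies to~$(c,b)$. If $v(c) > 0$, it applies
  to~$(c,b')$ with $b'$ as in~\eqref{E:child}. In both cases, $q^2 \equiv 1 \bmod 2^{n-1}$.

  So let $b$ be integral and $c$ a unit, and denote reduction by a bar. The reduction of
  $f_c^{\circ 2} - b = x^4 + 2 c x^2 + \ldots$ has a pair of nonzero roots~$\pm\rho$.
  The $A_j(\bar{c})$ form a cycle of~$f_{\bar{c}}$, and $f_{\bar{c}}(\rho) = f_{\bar{c}}(-\rho)$,
  so one of~$\pm\rho$, say~$\rho$, is not on this cycle. Let $b''$ be a root of
  $f_c^{\circ 2} - b$ reducing to~$\rho$. The pair $(c,b'')$ is $(n-2)$-split over~$F(b'')$,
  whose degree over~$F$ divides~$4$. By~\eqref{E:sep} we can reduce, so
  $(\bar{c}, \rho)$ is $(n-2)$-split over~$\F_{q^4}$. Proposition~\ref{P:periodic} gives
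  \[ v_2(q^2 - 1) + 2 = v_2(q^8 - 1) \ge \frac{n-2}{r} - r + 1 \ge \frac{n}{r} - r \,. \qedhere \]
\end{proof}

%=============================================================================

\section{An application to polynomials over the rationals} \label{S:Q}

Over~$\Q$, the primes dividing $c$ and~$c+2$ are all that we need. (These primes also
supply some of the quadratic characters that are used in~\cite{Stoll2026} to study the
numbers~$A_n(c)$ modulo squares.)

\begin{proof}[Proof of Theorem~\ref{T:main}~\eqref{T:main2}]
  Assume that $n \ge 5$. By Lemma~\ref{L:split}~\eqref{L:split3}, $(c,b)$ is $n$-split
  over~$\Q$, hence over every~$\Q_p$. Write $c = c_1/c_2$ in lowest terms. By
  Proposition~\ref{P:two}, $c_2$ is even. So the numerators $c_1$ of~$c$ and $c_1 + 2 c_2$
  of~$c + 2$ are odd. Applying Proposition~\ref{P:odd} to each of their prime divisors,
  we find that
  \[ c_1 \equiv \pm 1 \bmod 2^{n-1} \qquad\text{and}\qquad c_1 + 2 c_2 \equiv \pm 1 \bmod 2^{n-1} \,. \]
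  The two numbers are congruent mod~$4$, so the signs agree. Then $2^{n-1}$ divides~$2 c_2$,
  which means that $n \le \nu(c) + 2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:Z}]
  Let $f$ be as in~\eqref{E:f} and set $c = c(f)$ and $b = k_1/2$. By~\eqref{E:normal},
  $f^{\circ n}$ is irreducible if and only if $f_c^{\circ n} - b$ is. Since $4c \in \Z$,
  we have $\nu(c) \le 2$, and the first statement follows from
  Theorem~\ref{T:main}~\eqref{T:main2}.

  For the second statement, we have to show that $(c,b)$ is not $4$-split when
  $c \notin 4\Z$. If $k_1$ is even, then $c \in \Z$ and $v_2(c) \le 1$, so this follows from
  Proposition~\ref{P:two}. Let $k_1$ be odd, and put
  \[ h(x) = f_c(x + b) - b = x^2 + k_1 x + k_0 k_2 \,. \]
  If $(c,b)$ is $4$-split, then $h^{\circ 4}(x) = g_1(x) g_1(-x - k_1)$, where
  $g_1(x) = g(x + b)$ is in~$\Z[x]$ by Gauss's lemma. Reducing mod~$2$, we obtain
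  \[ x^{16} + x + \epsilon = \bar{g}_1(x) \bar{g}_1(x + 1) \]
  with $\epsilon \in \F_2$. The left hand side is separable, so none of its roots~$\beta$
  can be conjugate to~$\beta + 1$ over~$\F_2$. But for $\epsilon = 1$ every root satisfies
  $\beta^{16} = \beta + 1$, and for $\epsilon = 0$ the roots in $\F_4 \setminus \F_2$
  satisfy $\beta^2 = \beta + 1$. This is a contradiction.
\end{proof}

\begin{Remark}
  We also get a bound that is independent of~$\nu(c)$ when the denominator of $c \in \Q$
  is prime to~$3$. In this case $3$ divides $A_2(c) = c(c+1)$ or~$c+2$, and
  Corollary~\ref{C:periodic} or Proposition~\ref{P:odd}~\eqref{P:odd2} gives $n \le 14$.
  So if $f \in \Q[x]$ is quadratic and $f^{\circ n}$ is newly reducible with $n \ge 15$,
  then the denominator of~$c(f)$ is divisible by $3 \cdot 2^{n-2}$.
\end{Remark}

%=============================================================================

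\section{Polynomials over number fields} \label{S:K}

We fix $D \ge 1$. As in~\cite{Stoll2019}, let
\[ a_r(x) = x^{2^{r-1}} A_r(x^{-1}) \in \Z[x] \,. \]
For $r \ge 1$, we define
\[ H_r = \prod_{i=1}^D a_r(X_i)^2 - 1 \in \Z[X_1, \ldots, X_D] \,. \]
Corollary~\ref{C:periodic} will imply that the conjugates of~$1/c$ nearly satisfy the
first few equations $H_r = 0$. So we look at the exact solutions first. We use the
theorem of Siegel and Mahler on unit equations (see~\cite[Chapter~5]{BG}): if $L$ is a
number field and $S$ is a finite set of places of~$L$ containing the infinite ones, then
$x + y = 1$ has only finitely many solutions in $S$-units.

\begin{Lemma} \label{L:null}
  There are effectively computable integers $R \ge 2$ and $M, \mu \ge 1$ and a polynomial
  $Q \in \Z[x]$ with $Q(0) = 1$, all depending only on~$D$, such that
  \[ M X_1^\mu Q(X_1) \in \langle H_1, \ldots, H_R \rangle \subset \Z[X_1, \ldots, X_D] \,. \]
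\end{Lemma}

\begin{proof}
  Let $V \subset \bar{\Q}^D$ be the set of common zeros of all the~$H_r$, and let
  $(u_1, \ldots, u_D) \in V$ with $u_1 \neq 0$. We claim that $z = 1/u_1$ is an algebraic
  integer. Choose $L$ and~$S$ such that all the nonzero~$u_i$ are $S$-units in~$L$. For each~$r$,
  the $a_r(u_i)$ are $S$-integers with product~$\pm 1$, so they are $S$-units. Hence
  $A_r(z) = z^{2^{r-1}} a_r(u_1)$ is an $S$-unit for every $r \ge 1$. From
  \[ \frac{A_{r+1}(z)}{z} - \frac{A_r(z)^2}{z} = 1 \]
  we see that the $A_r(z)$ take only finitely many values. So $z$ is a root of $A_j - A_i$
  for some $j > i$. This is a monic polynomial in~$\Z[x]$, which proves the claim.

  The projection of~$V$ to the first coordinate is constructible, so it is finite or
  cofinite in~$\bar{\Q}$. By the claim, it contains no rational integer $\ge 2$, so it is finite.
  Take a monic polynomial in~$\Z[x]$ that vanishes at the inverses of its nonzero elements,
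  and let $Q_0$ be the reciprocal polynomial. Then $Q_0(0) = 1$, and $X_1 Q_0(X_1)$ vanishes
  on~$V$. By the Nullstellensatz, some power $X_1^\mu Q_0(X_1)^\mu$ is a linear combination
  of finitely many~$H_r$ with coefficients in $\Q[X_1, \ldots, X_D]$. We set $Q = Q_0^\mu$
  and let $M$ be a common denominator.

  Since an identity of the required form exists, one can be found by enumerating all
  candidates. This shows that the data are effectively computable.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}~\eqref{T:main1} and~\eqref{T:main3}]
  We can assume that $n \ge 2$. By Lemma~\ref{L:split}~\eqref{L:split3}, $(c,b)$ is $n$-split
  over~$K$ and over all its completions. If $\nu(c) = 0$, then $c$ is integral at some prime
  above~$2$. Its ramification index is at most~$D$, so Proposition~\ref{P:two}
  gives~\eqref{T:main1}.

  Now let $\nu(c) > 0$, and let $R$, $M$, $\mu$ and~$Q$ be as in Lemma~\ref{L:null}. Write
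  $\fd$ for the denominator ideal of~$c$; it is divisible by all primes above~$2$. At a prime
  $\fp \mid \fd$, we have $v_\fp(A_r(c)) = 2^{r-1} v_\fp(c)$, and at all other primes
  $A_r(c)$ is integral. So $A_r(c) \neq 0$ and
  \[ A_r(c) \CO_K = \fa_r \fd^{-2^{r-1}} \]
  with an integral ideal~$\fa_r$ coprime to~$\fd$. With $u = 1/c$, this gives
  \begin{equation} \label{E:ideal}
    a_r(u) \CO_K = \fa_r \fa_1^{-2^{r-1}} \,.
  \end{equation}

  Set $B = n/R - R - 2$. Every prime~$\fp$ dividing $\fa_1 \cdots \fa_R$ is odd and
  divides~$\fa_r$ for some $2 \le r \le R$, since $A_2(c) = c(c+1)$. So
  $v_2\bigl((N\fp)^2 - 1\bigr) \ge B$ by Corollary~\ref{C:periodic}. By~\eqref{E:ideal},
  for $r \le R$ the rational number $N_{K/\Q}(a_r(u))^2$ is a product of integral powers of
  these~$(N\fp)^2$. Let $u_1, \ldots, u_D$ be the images of~$u$ under the embeddings
  $K \to \bar{\Q}_2$. We conclude that
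  \[ v_2\bigl(H_r(u_1, \ldots, u_D)\bigr) = v_2\bigl(N_{K/\Q}(a_r(u))^2 - 1\bigr) \ge B
     \qquad\text{for $1 \le r \le R$.}
  \]
  All the~$u_i$ have positive valuation, and we can order them so that $v_2(u_1) = \nu(c)$.
  Then $Q(u_1)$ is a unit, and evaluating the relation in Lemma~\ref{L:null} at
  $(u_1, \ldots, u_D)$ gives $v_2(M) + \mu \nu(c) \ge B$. In other words,
  \[ n \le R \bigl(R + 2 + v_2(M) + \mu \nu(c)\bigr) \,. \]
  This proves~\eqref{T:main3} with
  $C(D) = \max\bigl\{4 + \log_2 D,\; R (R + 2 + v_2(M) + \mu)\bigr\}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:OK}]
  If $f \in \CO_K[x]$, then $4 c(f) \in \CO_K$, so $\nu(c(f)) \le 2$. By \eqref{E:normal}
  and Theorem~\ref{T:main}~\eqref{T:main3}, we can take $N(D) = \lceil 3 C(D) \rceil$.
\end{proof}

%=============================================================================

\section{An example} \label{S:example}

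We show that the bound $n \le 4$ over~$\Q_2$ in Proposition~\ref{P:two} is attained.
For $y$ with $y^2 = (c+1)(c+2)$, let
\[ G_y(x) = x^4 + 2 x^3 + 2 (c+1) x^2 + (4c + 4 + 2y) x + (c+2)(c+3) + 4y \,. \]
Multiplying out, we find that
\[ G_y(x) G_y(-x) = f_c^{\circ 3}(x) + (8 c^3 + 52 c^2 + 107 c + 68) + 8 (c+2)(c+3) y \,. \]
By Hensel's lemma, the cubic in parentheses has a root $c \in \Z_2$ with $v_2(c) = 2$.
We take this root and set $b' = 8 (c+2)(c+3) y$ and $b = f_c(b') \in \Z_2$. Then
$g = G_y G_{-y}$ has coefficients in~$\Q_2$, and
\[ g(x) g(-x) = \bigl(f_c^{\circ 3}(x) + b'\bigr) \bigl(f_c^{\circ 3}(x) - b'\bigr)
              = f_c^{\circ 4}(x) - b \,.
\]
Since $v_2(y) = \frac{1}{2}$, we have $b' \notin \Q_2$, so $b$ is not of the
form~$A_j(c)$ with $j \ge 1$, and $f_c^{\circ 4} - b$ is separable. Hence $(c,b)$ is
$4$-split over~$\Q_2$.

So an argument at the prime~$2$ alone cannot rule out a factorization of this shape when
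$c(f) \in 4\Z$. Whether some quadratic polynomial over~$\Q$ has a newly reducible fourth
iterate is asked in~\cite{IJOSS}. For polynomials with integer coefficients,
Theorem~\ref{T:Z} shows that this is the only iterate for which the answer is not known.

%=============================================================================

\begin{thebibliography}{BGJT24}

\bibitem[ABC$^+$19]{ABCCF}
F.~Ahmad, R.~L.~Benedetto, J.~Cain, G.~Carroll and L.~Fang,
\emph{The arithmetic basilica: a quadratic PCF arboreal Galois group}, arXiv:1909.00039.

\bibitem[BGJT24]{BGJT}
R.~L.~Benedetto, D.~Ghioca, J.~Juul and T.~J.~Tucker,
\emph{Arboreal Galois groups of postcritically finite quadratic polynomials: the periodic case},
arXiv:2411.06745.

\bibitem[BG06]{BG}
E.~Bombieri and W.~Gubler, \emph{Heights in Diophantine geometry},
Cambridge University Press, 2006.

\bibitem[CCF$^+$12]{CCFHJO}
K.~Chamberlin, E.~Colbert, S.~Frechette, P.~Hefferman, R.~Jones and S.~Orchard,
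\emph{Newly reducible iterates in families of quadratic polynomials},
Involve \textbf{5} (2012), 481--495.

\bibitem[DHJ$^+$20]{DHJMS}
D.~DeMark, W.~Hindes, R.~Jones, M.~Misplon, M.~Stoll and M.~Stoneman,
\emph{Eventually stable quadratic polynomials over~$\Q$},
New York J. Math. \textbf{26} (2020), 526--561.

\bibitem[FS96]{FS}
B.~Fein and M.~Schacher, \emph{Properties of iterates and composites of polynomials},
J. London Math. Soc. (2) \textbf{54} (1996), 489--497.

\bibitem[FP23]{FP}
A.~Ferraguti and C.~Pagano,
\emph{Abelian dynamical Galois groups for unicritical polynomials}, arXiv:2303.04783.

\bibitem[Gok17]{Goksel}
V.~Goksel, \emph{Irreducibility of iterates of post-critically finite quadratic polynomials
over~$\Q$}, arXiv:1710.06821.

\bibitem[HJ22]{HJ}
S.~Hamblen and R.~Jones,
\emph{Roots of unity and higher ramification in iterated extensions}, arXiv:2211.02087.

\bibitem[IJO$^+$20]{IJOSS}
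P.~Illig, R.~Jones, E.~Orvis, Y.~Segawa and N.~Spinale,
\emph{Newly reducible polynomial iterates}, arXiv:2008.01222.

\bibitem[Jon08]{Jones2008}
R.~Jones, \emph{The density of prime divisors in the arithmetic dynamics of quadratic polynomials},
J. London Math. Soc. (2) \textbf{78} (2008), 523--544.

\bibitem[JB12]{JB}
R.~Jones and N.~Boston, \emph{Settled polynomials over finite fields},
Proc. Amer. Math. Soc. \textbf{140} (2012), 1849--1863.

\bibitem[Pin13]{Pink}
R.~Pink, \emph{Profinite iterated monodromy groups arising from quadratic polynomials},
arXiv:1307.5678.

\bibitem[Sto92]{Stoll1992}
M.~Stoll, \emph{Galois groups over~$\Q$ of some iterated polynomials},
Arch. Math. (Basel) \textbf{59} (1992), 239--244.

\bibitem[Sto19]{Stoll2019}
M.~Stoll, \emph{An application of ``Selmer group Chabauty'' to arithmetic dynamics},
arXiv preprint, December 2019.

\bibitem[Sto26]{Stoll2026}
M.~Stoll, \emph{When do all iterates of $x^2 + a$ have maximal Galois group?},
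arXiv:2611.14014.

\end{thebibliography}

\end{document}
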